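# A short proof of low-regularity well-posedness for time-like minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Ai–Ifrim–Tataru local well-posedness theorem for the time-like minimal surface equation, in all dimensions $n\ge2$ and for data of any size. We regularize the data at frequency $\lambda$ and let each point of the resulting smooth surface move in the normal direction as $\lambda$ increases. In the coordinates carried by this motion, the metric has one derivative in $L^1L^\infty$, by Hölder's inequality. Apart from classical local theory, the only result on wave equations that we quote is a linear Strichartz estimate of Tataru.

## 1. Introduction

Let $n\ge2$, and let $m=\mathrm{diag}(-1,1,\dots,1)$ be the Minkowski metric in the variables $x=(t,x')\in\mathbb R^{1+n}$. We write $\partial$ for the space-time gradient and $\partial'$ for the spatial gradient. The time-like minimal surface equation is
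$$\partial_a(\nu\, m^{ab}\partial_b u)=0,\qquad \nu=(1-u_t^2+|\partial' u|^2)^{-1/2}. \tag{1}$$
Put $u[t]=(u(t),u_t(t))$ and $\mathcal H^r=H^r\times H^{r-1}$. The scaling exponent is $s_c=\frac n2+1$.

**Known results.** General quasilinear equations of this type are locally well-posed for $s>s_c+1$ (Hughes, Kato and Marsden [4]). Smith and Tataru [8] lowered this to $s>s_c+\frac34$ for $n=2$ and $s>s_c+\frac12$ for $n\ge3$. For (1), Ai, Ifrim and Tataru [1] proved well-posedness for
$$s>s_c+\tfrac38\quad(n=2),\qquad s>s_c+\tfrac14\quad (n\ge3).$$
Their paper has 147 pages. It builds on [8] and uses paracontrolled energy functionals and normal forms.

Moschidis and Rodnianski [6] reached $s>s_c+\frac16$ for $n=3$ in any codimension, for the parametric problem with small periodic data. They remark that their proof extends to $n\ge4$. They solve an elliptic–parabolic system to obtain coordinates in which $\partial g\in L^1L^\infty$, and then apply Tataru's Strichartz estimate [10].

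We prove the following. Set
$$s_2=s_c+\tfrac38,\qquad s_n=s_c+\tfrac16+\tfrac1{6n}\quad(n\ge3).$$

**Theorem.** *Let $s>s_n$ and $M,\kappa>0$. Let $\mathcal D$ be the set of data $\mathbf u=(u_0,u_1)$ with*
$$\|\mathbf u\|_{\mathcal H^s}<M,\qquad \inf\,(1-u_1^2+|\partial'u_0|^2)>\kappa .$$
*There are an interval $I=[-T_*,T_*]$, with $T_*=T_*(n,s,M,\kappa)>0$, and a map $\mathbf u\mapsto u$ on $\mathcal D$ with the following properties.*

1. *(Existence.) $u$ is a uniformly time-like solution of (1), with $u[\cdot]\in C(I;\mathcal H^s)$ and $u[0]=\mathbf u$.*
2. *(Continuous dependence and higher regularity.) For every $r\ge s$, the map is continuous from $\mathcal D\cap\mathcal H^r$ to $C(I;\mathcal H^r)$, and $\|u[\cdot]\|_{C(I;\mathcal H^r)}\lesssim\|\mathbf u\|_{\mathcal H^r}$.*
3. *(Uniqueness.) For $H^\infty$ data, $u$ is the classical solution. Hence every $u$ is the unique limit of smooth solutions.*
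4. *(Weak Lipschitz dependence.) $\|(u-\tilde u)[\cdot]\|_{C(I;\mathcal H^{1/2})}\lesssim\|\mathbf u-\tilde{\mathbf u}\|_{\mathcal H^{1/2}}$ for $\mathbf u,\tilde{\mathbf u}\in\mathcal D$.*

Every time-like datum in $\mathcal H^s$ lies in some $\mathcal D$, and $\frac16+\frac1{6n}<\frac14$ for $n\ge3$. So this contains the main theorem of [1] (Theorem 1.3 there). We do not recover the exponent $\frac16$ of [6], and we neither use nor reprove the auxiliary theorems of [1].

**What is new.** The contribution is the proof. Let $u_\lambda$ be the solution whose data are truncated at frequency $\lambda$, and let $D=\lambda\partial_\lambda$. We parametrize the graph of $u_\lambda$ by a map $X_\lambda$ whose variation $DX=\phi N$ is normal. This requires only an ordinary differential equation. The metric $g$ and the second fundamental form $h$ then satisfy
$$Dg=-2\phi h,\qquad \Box_g\phi+h^{ab}h_{ab}\,\phi=0 .$$
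In $L^2L^\infty$, the sizes of $\phi$ and $h$ will be $\lambda^{-3/2-\delta}$ and $\lambda^{1/2}$, and each derivative costs a factor $\lambda$. The first identity then gives $\|D\partial g\|_{L^1L^\infty}\lesssim\lambda^{-\delta}$, which is integrable against $d\lambda/\lambda$. So Tataru's estimate applies to the second identity, and it returns the bound on $\phi$. We need no paradifferential calculus, normal forms or elliptic gauge equations, and we do not use [8].

Several ideas come from elsewhere. The plan of combining good coordinates with [10] is from [6]. The family $u_\lambda$ is used in [1] and [5], and the regularization method goes back to Bona and Smith [2]. Fixing a gauge by transport in a scale parameter is in the spirit of Tao's caloric gauge [9].

## 2. Tools

### Classical theory

"Smooth" means $H^\infty=\bigcap_kH^k$. The principal symbol of (1) is given by the metric $g=m+du\otimes du\ge m$, so hypersurfaces of slope less than $1$ are space-like. We use the solvability of linear wave equations with $C_b^\infty$ coefficients from uniformly space-like hypersurfaces, and the following two facts [3, 4, 11].

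**(C1)** Smooth time-like data have a unique smooth solution. It persists as long as $\partial u$ stays in a compact subset of the time-like region and $\partial^2u\in L^1L^\infty$. For $r>s_c$,
$$\|u[t]\|_{\mathcal H^r}\le C\exp\big(C\|\partial^2u\|_{L^1L^\infty}\big)\|u[0]\|_{\mathcal H^r},$$
where $C$ depends on $r$ and on that compact set.

**(C2)** (Cauchy stability.) Let $\Omega=\{\tau_-(x')\le t\le\tau_+(x')\}$, where $\tau_-<0<\tau_+$ are $C_b^\infty$ functions of slope at most $\frac12$. A smooth uniformly time-like solution on $\Omega$ is determined by its data and extends to a uniform neighbourhood of $\Omega$. Nearby smooth data have solutions there, and these depend smoothly on the data.

### The Strichartz estimate

Let $P_\mu$, $\mu=1,2,4,\dots$, be the inhomogeneous spatial Littlewood–Paley projections. Put $\gamma_2=\frac56$, and $\gamma_n=\frac n2-\frac13$ for $n\ge3$.

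**Theorem (Tataru [10]).** *Let $g$ be a Lorentzian metric on $[-1,1]\times\mathbb R^n$. Suppose that $g$ and $g^{-1}$ are bounded, the time slices are uniformly space-like, and $\|\partial g\|_{L^1L^\infty}\le1$. Then for $\gamma>\gamma_n$ and $\mu\ge2$,*
$$\|P_\mu f\|_{L^2L^\infty}\lesssim\mu^{\gamma-1}\big(\|\partial f\|_{L^\infty L^2}+\|g^{ab}\partial_a\partial_bf\|_{L^1L^2}\big). \tag{2}$$

For $n\ge3$ this is the estimate with a loss of $\frac16$ derivative. For $n=2$ it follows from the $L^4L^\infty$ estimate, which loses $\frac1{12}$. Applied directly in graph coordinates, it gives well-posedness only for $s>s_c+\frac23$, or $s>s_c+\frac56$ if $n=2$.

### Multipliers on $H^{\pm1/2}$

Let $q_*=\frac{2n}{n-1}$. Then $H^{1/2}\subset L^{q_*}$ and $\frac1{q_*}+\frac1{2n}=\frac12$. Define
$$\|F\|_{\mathcal M}=\|F\|_{L^\infty}+\Big(\int\|F(\cdot+z)-F\|_{L^{2n}}^2\frac{dz}{|z|^{n+1}}\Big)^{1/2}.$$
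The finite-difference formula for the $H^{1/2}$ norm, Hölder's inequality and duality give
$$\|Ff\|_{H^{\pm1/2}}\lesssim\|F\|_{\mathcal M}\|f\|_{H^{\pm1/2}}.$$
Composition with Lipschitz functions preserves $\mathcal M$. By Sobolev embedding, $H^r\subset\mathcal M$ for $r>n/2$. Splitting the integral at $|z|=1/\mu$ gives, for any $\mu>0$,
$$\|F\|_{\mathcal M}\lesssim\|F\|_{L^\infty}+\mu^{1/2}\|F\|_{L^{2n}}+\mu^{-1/2}\|\partial'F\|_{L^{2n}}. \tag{3}$$

### Geometry

Let $X$ parametrize a time-like hypersurface of Minkowski space, with unit normal $N$. Put
$$g_{ab}=\partial_aX\cdot\partial_bX,\quad h_{ab}=N\cdot\partial_a\partial_bX,\quad \rho=|\det g|^{1/2},\quad V=h^{ab}h_{ab}.$$
Let $\nabla$ be the connection of $g$, with Christoffel symbols $\Gamma$, and let $\Box=\nabla^a\nabla_a$. Then $\nabla_a\nabla_bX=h_{ab}N$ and $\partial_aN=-h_a^b\partial_bX$. We write $|W|$ for the Euclidean norm of the components of a tensor, and $*$ for linear combinations of contractions.

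In graph coordinates,
$$N=\nu(-m^{ab}\partial_bu,1),\qquad h=\nu\,\partial^2u,\qquad\rho=\nu^{-1},$$
and (1) says that $\operatorname{tr}h=0$. The Codazzi equation says that $\nabla h$ is symmetric, and the Gauss equation says that $\mathrm{Riem}=h*h$. Hence $\nabla_ah^{ab}=0$, and we have Simons' identity [7] $\Box h=h*h*h$.

Let $u$ be a family of solutions, let $D$ be the derivative in the parameter, and put $v=Du$. Parametrize the graphs by $X=(\Phi,u\circ\Phi)$, where
$$D\Phi^a=-(\nu^2v\,m^{ab}\partial_bu)\circ\Phi. \tag{4}$$
Then $DX=\phi N$ with $\phi=\nu v$. (We omit composition with $\Phi$ from the notation.) Differentiating the definitions gives $DN=-\nabla^a\phi\,\partial_aX$ and
$$Dg=-2\phi h,\qquad Dh_{ab}=\nabla_a\nabla_b\phi-\phi\,h_{ac}h^c_b. \tag{5}$$
Since $\operatorname{tr}h=0$ throughout, we get $D\rho=0$ and the Jacobi equation
$$\Box\phi+V\phi=0. \tag{6}$$
From (5) and $\nabla_ah^{ab}=0$ we also get
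$$D(\rho V)=\partial_aA^a+B,\qquad A^a=2\rho\,h^{ab}\partial_b\phi,\quad B=2\rho\,\phi\operatorname{tr}h^3. \tag{7}$$
By (5), $D\Gamma$ is a tensor of the form $g^{-1}*\nabla(\phi h)$. Induction on $k$ therefore gives
$$D\nabla^kh=\nabla^{k+2}\phi+\sum_{i+j+l=k}\nabla^i\phi*\nabla^jh*\nabla^lh. \tag{8}$$
Finally, commuting $\nabla$ with $\Box$ in Simons' identity and in (6) gives, for $W\in\{h,\phi\}$ and $0\le k'\le k$,
$$\nabla^{k-k'}\Box\nabla^{k'}W=\sum_{i+j+l=k}\nabla^ih*\nabla^jh*\nabla^lW. \tag{9}$$

## 3. The bootstrap

By part 2 of the theorem, we may assume $s<s_c+\frac12$. Note that $s_n=\frac74+(1-\frac1{2n})\gamma_n$. Fix $\gamma\in(\gamma_n,\frac n2)$ so that
$$\sigma:=\tfrac74+\big(1-\tfrac1{2n}\big)\gamma<s,\qquad\text{and put }\ \delta=s-\sigma.$$
Since $\frac{n-1}2<\gamma<\frac n2$, we have
$$\sigma>\gamma+\tfrac32>\tfrac n2+1. \tag{10}$$

Let $\lambda_0$ be a large power of $2$, and put $T=1/\lambda_0$. Implicit constants may depend on $n,s,M,\kappa$ and on the number of derivatives. They never depend on $\lambda_0$ or $\lambda$.

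Fix $\mathbf u\in\mathcal D$. Let $J_\lambda$ be the Fourier multiplier $\zeta(\xi/\lambda)$, where $\zeta\in C_c^\infty$ is real, even and equal to $1$ near $0$. For $\lambda\ge\lambda_0$, the data $J_\lambda\mathbf u$ are uniformly time-like. Let $u_\lambda$ be their solution, and put
$$D=\lambda\partial_\lambda,\qquad v_\lambda=Du_\lambda,\qquad c_\lambda=\|DJ_\lambda\mathbf u\|_{\mathcal H^1}\lesssim\lambda^{1-s}.$$

### The data and the first solution

In graph coordinates, an expression has *weight $j$* if it is a sum of terms
$$F(\partial u)\,\partial^{j_1}\partial u\cdots\partial^{j_l}\partial u,\qquad j_i\ge1,\quad \textstyle\sum j_i=j,$$
with $F$ of class $C^\infty$ on the time-like region. Examples are $\partial^jg$ and $\nabla^{j-1}h$. Using (1), we may take all the derivatives $\partial^{j_i}$ to be spatial.

Suppose that at time $t$ the solution is uniformly time-like and $\|u[t]\|_{\mathcal H^r}\lesssim\lambda^{r-s}$ for all $r\ge s$. If $G$ has weight $j\ge1$, the Gagliardo–Nirenberg inequality gives $\|G\|_{L^q}\lesssim\|\partial'^j\partial u\|_{L^q}$. Since $\delta<s-s_c<\frac12$, Bernstein's inequality yields
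$$\|G\|_{L^q}\lesssim\lambda^{j-n/q-\delta}\quad(2n\le q\le\infty),\qquad \|G\|_{L^2}\lesssim\lambda^{j+1-s}\quad(j>n). \tag{11}$$

This applies to $u_\lambda$ at $t=0$. The data of $v_\lambda$ have frequency comparable to $\lambda$, and the higher time derivatives of $v_\lambda$ are given by the linearized equation. So at $t=0$,
$$\|\nabla^kh\|_{L^2}\lesssim\lambda^{k+2-s}\quad(k\ge n),\qquad\|\nabla^k\phi\|_{L^2}\lesssim\lambda^{k-1}c_\lambda\quad(k\ge0). \tag{12}$$

By (C1), the bounds (11) also apply to $u_{\lambda_0}$ as long as $\|\partial^2u_{\lambda_0}\|_{L^1L^\infty}$ is small. On $|t|\le T$ they bound this norm by $C\lambda_0^{-\delta}$. Hence $u_{\lambda_0}$ exists for $|t|\le T$ and satisfies (11) there.

### Norms

We work on the fixed slab $S=[-T,T]\times\mathbb R^n$, with coordinates $y=(y^0,y')$. A *slice* is a graph $\Sigma=\{y^0=\psi(y')\}\subset S$ with $\psi\in C_b^\infty$ and $|\partial'\psi|\le\frac12$. Functions on $\Sigma$ are regarded as functions of $y'$. Let $R_\Sigma=\{-T\le y^0\le\psi\}$. Define
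$$\|f\|_{p,q}=\|f\|_{L^p_{y^0}L^q_{y'}}\ \ (p<\infty),\qquad \|f\|_{\infty,q}=\sup_\Sigma\|f\|_{L^q(\Sigma)},$$
$$\|f\|_*=\sup_\Sigma\|f\|_{H^{1/2}(\Sigma)}+\|\partial f\|_{L^\infty_{y^0}H^{-1/2}_{y'}},$$
$$\langle f\rangle_\lambda=\max\big\{\lambda^{\frac1p+\frac nq}\|f\|_{p,q}:\ (p,q)=(\infty,\infty),\ (\infty,2n),\ (2,\infty),\ (2,4n)\big\}.$$
The four weights in $\langle f\rangle_\lambda$ are $1$, $\lambda^{1/2}$, $\lambda^{1/2}$ and $\lambda^{3/4}$.

### Good parametrizations

Let $X^0(y)=(y,u_{\lambda_0}(y))$, with metric $g^0$. Consider a map $X=(\Phi,u_\lambda\circ\Phi)$ on $S$ with $X-X^0$ smooth. We call it **$\lambda$-good** if the following hold in the coordinates $y$.

- **(G1)** $|X-X^0|\le T/10$, $\ |\partial X-\partial X^0|\le\eta$, and $\|g-g^0\|_{L^\infty\mathcal M}\le1$.
- **(G2)** $\|\partial^kg\|_{\infty,\infty}\le\lambda^k$ and $\|\partial^kg\|_{1,\infty}\le\lambda^{k-1}$, for $1\le k\le n+2$.
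- **(G3)** $\langle\nabla^kh\rangle_\lambda\le\lambda^{k+1}$ for $0\le k\le3n$, and $\|\nabla^kh\|_{\infty,2}\le\lambda^{k+2-\sigma}$ for $n\le k\le3n$.
- **(G4)** $\big|\int_{R_\Sigma}\rho Vfw\,dy\big|\le\lambda_0^{-\delta/2}\|f\|_*\|w\|_*$ for all slices $\Sigma$ and all smooth $f,w$.

Here $\eta\le\frac1{10}$ is fixed, independently of $\lambda_0$, so that (G1) keeps $\partial u_\lambda$ in a compact subset of the time-like region.

By (G1), $\Phi$ is a bi-Lipschitz map onto a region $\Omega$ as in (C2). So $|W|$ has comparable values in the coordinates $x$ and $y$. All slices are uniformly space-like, since $g\ge m$ in the coordinates $x$. For $|t|\le T/2$, the set $\Sigma_t=\Phi^{-1}(\{t\}\times\mathbb R^n)$ is a slice.

**Proposition 1.** *If $\lambda_0=\lambda_0(n,s,M,\kappa)$ is large enough, the family $X_\lambda$ defined by (4) and $X_{\lambda_0}=X^0$ exists for all $\lambda\ge\lambda_0$, and $X_\lambda$ is $\lambda$-good.*

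In Sections 4 and 5 we fix $\lambda$ and a $\lambda$-good $X$. In Section 6 we integrate in $\lambda$ and prove the proposition.

## 4. Linear estimates

**Lemma 2.** *For every smooth tensor $W$ and every slice $\Sigma$,*
$$\|\nabla W\|_{\infty,2}\lesssim\|\nabla W\|_{L^2(\Sigma)}+\|\Box W\|_{1,2}+\lambda\|W\|_{\infty,2}, \tag{13}$$
$$\langle\nabla W\rangle_\lambda\lesssim\lambda^\sigma E,\qquad E:=\sum_{j=0}^{n+1}\lambda^{-j}\|\nabla^jW\|_{\infty,2}+\sum_{j=0}^n\lambda^{-j-1}\|\nabla^j\Box W\|_{1,2}. \tag{14}$$
*If $W$ is a scalar, the term containing $\|W\|_{\infty,2}$ can be omitted from both estimates.*

*Proof.* Let $L=g^{ab}\partial_a\partial_b$ act on components. Put $\beta(y^0)=\sum_{j=1}^{n+2}\lambda^{1-j}\|\partial^jg(y^0)\|_{L^\infty}$. By (G2), $\int\beta\lesssim1$. Also by (G2) and the Leibniz rule,
$$\sum_{j\le k}\lambda^{-j}|\partial^jW|\approx\sum_{j\le k}\lambda^{-j}|\nabla^jW|\qquad(k\le n+2), \tag{15}$$
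$$|L\partial^kW-\partial^k\Box W|\lesssim\beta\sum_{j\le k+1}\lambda^{k+1-j}|\partial^jW|\qquad(k\le n). \tag{16}$$
For a scalar, these sums may start at $j=1$. This accounts for the last assertion of the lemma.

*Energy.* For each component $f$ of $W$, consider the current $\mathcal J^a=\nabla^af\,\nabla^0f-\frac12g^{a0}\nabla^bf\,\nabla_bf$. Its flux density through any slice is comparable to $|\partial f|^2$, and
$$|\partial_a\mathcal J^a|\lesssim|\partial f|\,(|Lf|+\beta|\partial f|).$$
Integrate over $\{\psi\le y^0\le\tau\}$ and over $\{\tau\le y^0\le\psi\}$, where $\psi$ defines $\Sigma$. By (16) with $k=0$ and Gronwall's inequality in $\tau$, we get the bound (13) on the slices $y^0=\tau$. Integrating between $\Sigma$ and an arbitrary slice then gives (13).

*Strichartz.* We first check that on $S$, for all dyadic $\mu$,
$$\|P_\mu\partial f\|_{2,\infty}\lesssim\mu^\gamma K,\qquad K:=\|\partial f\|_{\infty,2}+\|Lf\|_{1,2}. \tag{17}$$
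If $\mu T\le1$, this follows from Bernstein's inequality, since $T^{1/2}\mu^{n/2}\le\mu^\gamma$.

If $\mu T>1$, rescaling gives (2) on $S$, with an extra factor $T^{\gamma-(n-1)/2}\le1$. This handles the spatial derivatives. For the time derivative, write $\partial_0^2f=b^{ia}\partial_i\partial_af+Lf/g^{00}$ with $i\ge1$. Then
$$\partial_0^2P_\mu f=b^{ia}\partial_i\partial_aP_\mu f+F,\qquad\|F\|_{1,\infty}\lesssim\mu^{n/2}K,$$
because the kernel of $[P_\mu,b]\partial_i$ has $L^2$ norm $O(\mu^{n/2}\|\partial'b\|_{L^\infty})$ in the integration variable. Taylor's formula in $y^0$, with step $\pm\tau$ and $\tau\le T$, gives
$$\|\partial_0P_\mu f\|_{2,\infty}\lesssim\tau^{-1}\|P_\mu f\|_{2,\infty}+\tau\mu\|P_\mu\partial f\|_{2,\infty}+\tau^{1/2}\|F\|_{1,\infty}.$$
Take $\tau$ to be a small multiple of $1/\mu$ and absorb the middle term. This proves (17).

Now apply (17) and Bernstein's inequality to $W$ and to $\partial'^nW$. By (15) and (16),
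$$\mu^{-\gamma}\|P_\mu\partial W\|_{2,\infty}+\mu^{-n/2}\|P_\mu\partial W\|_{\infty,\infty}\lesssim\min\{1,(\lambda/\mu)^n\}\,\lambda E.$$
For a non-scalar $W$ we must also bound $\nabla W-\partial W=O(|\Gamma||W|)$. Here $|W|\lesssim\lambda^{n/2}E$ by Sobolev's inequality, while $|\Gamma|\lesssim\lambda$ and $\|\Gamma\|_{2,\infty}\lesssim\lambda^{1/2}$ by (G2). Summing in $\mu$, we obtain
$$\|\nabla W\|_{\infty,2}+\lambda^{-\gamma}\|\nabla W\|_{2,\infty}+\lambda^{-n/2}\|\nabla W\|_{\infty,\infty}\lesssim\lambda E.$$
By Hölder's inequality, the four terms in $\langle\nabla W\rangle_\lambda$ are at most $CE$ times $\lambda^{1+n/2}$, $\lambda^{1+n/2}$, $\lambda^{\gamma+3/2}$ and $\lambda^\sigma$ respectively. So (14) follows from (10). ∎

Define the Cauchy data of a scalar $f$ on a slice by
$$f[\Sigma]=\big(f,\ \rho\,g^{ab}\partial_a(y^0-\psi)\,\partial_bf\big)\big|_\Sigma.$$

**Lemma 3.** *If $f$ is smooth and $\Box f+Vf=0$, then for every slice $\Sigma'$,*
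$$\|f\|_*\lesssim\sup_\Sigma\|f[\Sigma]\|_{\mathcal H^{1/2}}\lesssim\|f[\Sigma']\|_{\mathcal H^{1/2}}. \tag{18}$$
*Moreover, if $f=\nu v$, $|t|\le T/2$ and $\|u_\lambda[t]\|_{\mathcal H^s}\lesssim1$, then*
$$\|f[\Sigma_t]\|_{\mathcal H^{1/2}}\approx\|v[t]\|_{\mathcal H^{1/2}}. \tag{19}$$

*Proof.* The first inequality in (18) holds for any smooth $f$. Indeed, on the slices $y^0=\tau$ we can solve for $\partial_0f$ in terms of $f[\Sigma]$ and $\partial'f$, and the coefficients are bounded in $\mathcal M$ by (G1).

The form $\omega\big((f_0,f_1),(w_0,w_1)\big)=\int(f_1w_0-f_0w_1)\,dy'$ puts $\mathcal H^r$ and $\mathcal H^{1-r}$ in duality. Green's formula reads
$$\omega(f[\Sigma],w[\Sigma])-\omega(f[\Sigma'],w[\Sigma'])=\Big(\int_{R_\Sigma}-\int_{R_{\Sigma'}}\Big)(w\Box f-f\Box w)\,\rho\,dy. \tag{20}$$

Consider the evolution of $\Box w=0$ from one slice to another. It is uniformly bounded on $\mathcal H^1$, by (13) and integration of $\partial_0w$. It preserves $\omega$, so by duality it is bounded on $\mathcal H^0$. By interpolation it is bounded on $\mathcal H^{1/2}$.

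Now let $\Box w=0$, with $w[\Sigma]$ smooth and of norm $1$ in $\mathcal H^{1/2}$. Then $\|w[\Sigma']\|_{\mathcal H^{1/2}}+\|w\|_*\lesssim1$. Take the supremum over such $w$ in (20) and use (G4):
$$\|f[\Sigma]\|_{\mathcal H^{1/2}}\lesssim\|f[\Sigma']\|_{\mathcal H^{1/2}}+\lambda_0^{-\delta/2}\|f\|_*.$$
Taking the supremum over $\Sigma$ and absorbing the last term proves (18).

For (19), note that the two components of $f[\Sigma_t]$ transform as a function and as a density. Bi-Lipschitz changes of variables preserve $H^{1/2}$ for functions and, by duality, $H^{-1/2}$ for densities. So we may compute in graph coordinates, where the data are
$$\big(\nu v,\ \ g^{00}v_t+g^{0i}\partial_iv+(g^{0a}\partial_a\log\nu)\,v\big).$$
The functions $\nu^{\pm1}$, $(g^{00})^{\pm1}$ and $g^{0i}$ are bounded in $\mathcal M$. The coefficient $g^{0a}\partial_a\log\nu$ is bounded in $L^n$, by (1) and the embedding $H^{s-2}\subset L^n$. Hence it multiplies $H^{1/2}$ into $H^{-1/2}$. This triangular map of $v[t]$ and its inverse are therefore bounded on $\mathcal H^{1/2}$. ∎

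## 5. Bounds for $h$ and $\phi$

Formula (8) loses two derivatives. The next lemma recovers them. For $W\in\{h,\phi\}$ put
$$Q_k(W)=\sum_{i+j+l=k}\big\|\,|\nabla^ih|\,|\nabla^jh|\,|\nabla^lW|\,\big\|_{1,2}.$$
This controls the $L^1L^2$ norm of (9).

**Lemma 4.** *We have $\langle\nabla^kh\rangle_\lambda\lesssim\lambda^{k+1}$ for every $k\ge0$.*

*Proof.* Suppose this holds for $k\le\ell$, where $\ell\ge3n$. The case $\ell=3n$ is (G3). We claim that for $3n\le k\le2\ell$,
$$Q_k(h)+\|\nabla^{k+1}h\|_{\infty,2}\lesssim\lambda^{k+3-\sigma}.$$

We argue by induction on $k$. In each term of $Q_k(h)$, let $l$ be the largest index. Then $n\le l\le k$ and $i,j\le\ell$. By (G3) and the induction hypotheses, the term is at most
$$\|\nabla^ih\|_{2,\infty}\|\nabla^jh\|_{2,\infty}\|\nabla^lh\|_{\infty,2}\lesssim\lambda^{i+\frac12}\lambda^{j+\frac12}\lambda^{l+2-\sigma}=\lambda^{k+3-\sigma}.$$
The bound for $\nabla^{k+1}h$ now follows from (12) and from (13) with $W=\nabla^kh$ and $\Sigma=\Sigma_0$. This proves the claim.

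Since $\ell+n\le2\ell$, we can apply (14) to $W=\nabla^\ell h$ with $E\lesssim\lambda^{\ell+2-\sigma}$. This gives the lemma for $k=\ell+1$. ∎

**Lemma 5.** *The function $\phi=\nu v_\lambda$ satisfies, for all $k\ge1$,*
$$\|\phi\|_*\lesssim\lambda^{-1/2}c_\lambda,\qquad\|\nabla^k\phi\|_{\infty,2}\lesssim\lambda^{k-1}c_\lambda, \tag{21}$$
$$\langle\nabla^k\phi\rangle_\lambda\lesssim\lambda^{k-1-\delta},\qquad\|\phi\|_{\infty,\infty}\lesssim\lambda^{-1-\delta},\qquad\|\phi\|_{2,\infty}\lesssim\lambda^{-3/2-\delta}. \tag{22}$$

*Proof.* The first bound follows from Lemma 3, since $\|v_\lambda[0]\|_{\mathcal H^{1/2}}\lesssim\lambda^{-1/2}c_\lambda$.

By Lemma 4, the terms of $Q_k(\phi)$ with $l=0$ are at most
$$\|\nabla^ih\|_{2,4n}\|\nabla^jh\|_{2,4n}\|\phi\|_{\infty,q_*}\lesssim\lambda^{i+\frac14}\lambda^{j+\frac14}\lambda^{-\frac12}c_\lambda=\lambda^kc_\lambda.$$
In the other terms we put both factors of $h$ in $L^2L^\infty$. Thus for $k\ge0$,
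$$Q_k(\phi)\lesssim\lambda^kc_\lambda+\sum_{l=1}^k\lambda^{k+1-l}\|\nabla^l\phi\|_{\infty,2}.$$
Induction with (12) and (13) gives (21), together with $Q_k(\phi)\lesssim\lambda^kc_\lambda$. Then (14) with $W=\nabla^{k-1}\phi$ gives
$$\langle\nabla^k\phi\rangle_\lambda\lesssim\lambda^{\sigma+k-2}c_\lambda\lesssim\lambda^{k-1-\delta}.$$

It remains to bound $\phi$ itself. Its frequencies $\mu>\lambda$ obey the last two bounds of (22), since $\|P_\mu\phi\|_{p,\infty}\lesssim\mu^{-1}\|\nabla\phi\|_{p,\infty}$. For $\mu\le\lambda$, Bernstein's inequality and (17) give
$$\|P_\mu\phi\|_{\infty,\infty}\lesssim\mu^{\frac{n-1}2}\lambda^{\frac12-s},\qquad\|P_\mu\phi\|_{2,\infty}\lesssim\mu^{\gamma-1}\lambda^{1-s}.$$
The first bound sums to $\lambda^{n/2-s}\le\lambda^{-1-\delta}$.

If $n\ge3$, then $\gamma>1$, and the second bound sums to $\lambda^{\gamma-s}\le\lambda^{-3/2-\delta}$. If $n=2$, then $\gamma<1$. We use the first bound for $\mu\le\lambda^{3/4}$ and the second for $\mu>\lambda^{3/4}$. The sum in $L^2L^\infty$ is at most a constant times
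$$\lambda^{\frac78-s}+\lambda^{\frac14+\frac34\gamma-s}\lesssim\lambda^{\sigma-\frac32-s}=\lambda^{-\frac32-\delta}.\qquad∎$$

## 6. Proof of Proposition 1

Suppose that $X_\mu$ exists and is $\mu$-good for $\lambda_0\le\mu\le\lambda$. We show that $X_\lambda$ satisfies (G1)–(G4) with an extra factor $C\lambda_0^{-\delta/2}\le\frac12$ on the right. We bound each quantity at $\lambda_0$ and then integrate its $D$-derivative, using
$$\int_{\lambda_0}^\lambda\mu^{e-\delta}\,\frac{d\mu}\mu\lesssim\lambda_0^{-\delta}\lambda^e\qquad(e\ge0). \tag{23}$$

**The starting values.** The solution $u_{\lambda_0}$ satisfies (11) at each time $|t|\le T$. The same bounds hold on every slice: integrate $\partial_tG$, which has weight $j+1$, over a time of at most $1/\lambda_0$. So $X^0$ satisfies (G2) and (G3) with an extra factor $C\lambda_0^{-\delta}$. Condition (G1) is trivial for $X^0$. For (G4), Hölder's inequality gives, for any $F$,
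$$\int_S|Ffw|\,dy\lesssim\|F\|_{1,n}\|f\|_*\|w\|_*, \tag{24}$$
and $\|\rho V\|_{1,n}\lesssim T\|h\|_{\infty,2n}^2\lesssim\lambda_0^{-\delta}$. In particular, $X^0$ is $\lambda_0$-good.

In the next four steps, $\phi$ and $h$ are taken at the parameter $\mu$, and we use Lemmas 4 and 5.

**(G1).** We have $|DX|\lesssim\mu^{-1-\delta}\le T\mu^{-\delta}$ and $|D\partial X|\lesssim|\nabla\phi|+|\phi||h|\lesssim\mu^{-\delta}$. Also
$$\|\phi h\|_{\infty,2n}+\mu^{-1}\|\partial(\phi h)\|_{\infty,2n}\lesssim\mu^{-1/2-\delta}.$$
So $\|Dg\|_{L^\infty\mathcal M}\lesssim\mu^{-\delta}$, by (3) and (5). Now apply (23).

**(G2).** By (5) and (15), for $k\le n+2$,
$$|D\partial^kg|\lesssim\sum_{i+j\le k}\mu^{k-i-j}|\nabla^i\phi|\,|\nabla^jh|.$$
Putting both factors in $L^\infty$ gives $\|D\partial^kg\|_{\infty,\infty}\lesssim\mu^{k-\delta}$. Putting both in $L^2L^\infty$ gives $\|D\partial^kg\|_{1,\infty}\lesssim\mu^{k-1-\delta}$. Since $k\ge1$, (23) applies.

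**(G3).** In the cubic terms of (8), put the first two factors in $L^\infty$. This gives
$$\langle D\nabla^kh\rangle_\mu\lesssim\mu^{k+1-\delta}.$$
For the $L^2$ norm on a slice, put the three factors in $L^2,L^\infty,L^\infty$ if $i\ge1$, and in $L^{q_*},L^{2n},L^\infty$ if $i=0$. This gives
$$\|D\nabla^kh\|_{\infty,2}\lesssim\mu^{k+1}c_\mu\lesssim\mu^{k+2-\sigma-\delta}.$$
The exponents $e=k+1-\frac1p-\frac nq$ are positive, and so is $e=k+2-\sigma$ for $k\ge n$. So (23) applies.

**(G4).** Let $\|f\|_*=\|w\|_*=1$. By (7) and (23), it suffices to prove
$$\Big|\int_{R_\Sigma}(\partial_aA^a+B)fw\,dy\Big|\lesssim\mu^{-\delta}. \tag{25}$$
The term $B$ is handled by (24), since
$$\|B\|_{1,n}\lesssim\|\phi\|_{2,\infty}\|h\|_{2,\infty}\|h\|_{\infty,2n}^2\lesssim\mu^{-\delta}.$$

Put $\mathcal A=|A|+\mu^{-1}|\partial A|$. Then $\mathcal A\lesssim(|h|+\mu^{-1}|\nabla h|)(|\nabla\phi|+\mu^{-1}|\nabla^2\phi|)$, so
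$$\|\mathcal A\|_{\infty,n}+\|\mathcal A\|_{1,\infty}+\mu^{1/2}\|\mathcal A\|_{1,2n}\lesssim\mu^{-\delta}. \tag{26}$$
Let $\chi$ be the positive part of $\min\{1,\ \mu(\psi-y^0),\ \mu(y^0+T)\}$. It vanishes on the boundary of $R_\Sigma$ and outside it, and $|\partial\chi|\lesssim\mu$. Hence
$$1_{R_\Sigma}\,\partial_aA^a=\partial_a(\chi A^a)+O(\mu\,\mathcal A\,1_Y),$$
where $Y$ is the part of $R_\Sigma$ within vertical distance $1/\mu$ of its top or bottom.

In the first term we integrate by parts. By (3) and (26),
$$\Big|\int_S\chi A^a(w\,\partial_af+f\,\partial_aw)\,dy\Big|\lesssim\|\chi A\|_{L^1\mathcal M}\lesssim\mu^{-\delta}.$$
The set $Y$ is covered by the graphs $y^0=\max\{\psi-\tau,-T\}$ and $y^0=-T+\tau$, for $0\le\tau\le1/\mu$. Each of these is a uniform limit of slices. By Fatou's lemma and (26),
$$\mu\int_Y\mathcal A\,|fw|\,dy\lesssim\|\mathcal A\|_{\infty,n}\|f\|_{\infty,q_*}\|w\|_{\infty,q_*}\lesssim\mu^{-\delta}.$$
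This proves (25).

**Continuation.** Suppose the family is good on $[\lambda_0,\Lambda]$. By (C2) and the ordinary differential equation (4), it extends past $\Lambda$, continuously in $H^\infty(S)$. The inequalities (G1)–(G4) hold at $\Lambda$ with a factor $\frac12$, so they persist a little beyond $\Lambda$.

Suppose instead that it is good on $[\lambda_0,\Lambda)$ with $\Lambda<\infty$. By Lemmas 4 and 5, each $\nabla^kh$ and $\nabla^kN$ is bounded, and each $\nabla^k\phi$ is bounded in $L^2\cap L^\infty$, uniformly on this interval. The quantity $D\partial^k\Gamma$ involves only covariant derivatives of $\phi h$ and derivatives of $\Gamma$ of order less than $k$. By induction, every $\partial^k\Gamma$ is bounded. So $DX=\phi N$ is bounded in every $H^k(S)$, and $X_\lambda-X^0$ converges in $H^\infty(S)$ as $\lambda\uparrow\Lambda$. The limit parametrizes a solution with data $J_\Lambda\mathbf u$ and is $\Lambda$-good.

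Hence the family exists and is good for all $\lambda\ge\lambda_0$. ∎

## 7. Proof of the theorem

Take $T_*=T/2$. By Proposition 1, every $u_\lambda$ exists on $I\times\mathbb R^n$. We now return to graph coordinates.

There $\nabla^kh-\nu\,\partial^{k+2}u$ has weight $k+1$ and involves only derivatives of $u$ of order at most $k+1$. By induction and Lemma 4,
$$|\partial^{k+2}u_\lambda|\lesssim\sum_{j\le k}\lambda^{k-j}|\nabla^jh|.$$
So at each time $t\in I$, an expression of weight $j\ge1$ is $O(\lambda^j)$ in $L^\infty$ and $O(\lambda^{j-1/2})$ in $L^{2n}$.

Since $v_\lambda=\phi/\nu$, we have $\partial^kv_\lambda=\sum_{j\le k}G_{k-j}\nabla^j\phi$, where $G_i$ has weight $i$. Apply (21) on $\Sigma_t$, using $L^{2n}\cdot L^{q_*}\subset L^2$ for the term $j=0$. This gives
$$\|v_\lambda[t]\|_{\mathcal H^k}\lesssim\lambda^{k-1}c_\lambda\qquad(t\in I,\ k=1,2,\dots). \tag{27}$$

**Parts 1–3.** Let $\mathbf u\in\mathcal D\cap\mathcal H^r$ with $r\ge s$. Using (27) with $k=1$ and with some $k\ge r+1$, we get
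$$\|P_\mu v_\lambda[t]\|_{\mathcal H^r}\lesssim\min\{\mu/\lambda,\lambda/\mu\}\,\lambda^{r-1}c_\lambda.$$
Now $u_{\Lambda'}-u_\Lambda=\int_\Lambda^{\Lambda'}v_\lambda\,d\lambda/\lambda$. Schur's test and Plancherel's theorem give, for $\Lambda'\ge\Lambda\ge\lambda_0$,
$$\|(u_{\Lambda'}-u_\Lambda)[\cdot]\|_{C(I;\mathcal H^r)}^2\lesssim\int_\Lambda^\infty(\lambda^{r-1}c_\lambda)^2\,\frac{d\lambda}\lambda\lesssim\|\mathbf u_{\gtrsim\Lambda}\|_{\mathcal H^r}^2. \tag{28}$$
Here $\mathbf u_{\gtrsim\Lambda}$ is the part of $\mathbf u$ at frequencies above a fixed multiple of $\Lambda$.

Thus $u_\Lambda$ converges in $C(I;\mathcal H^r)$ to a limit $u$. Since $\partial u_\Lambda\to\partial u$ uniformly, $u$ is a uniformly time-like solution of (1) with data $\mathbf u$. The bound in part 2 follows from (28) with $\Lambda=\lambda_0$ and from (C1) for $u_{\lambda_0}$. The same bound holds for every $u_\lambda$.

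Each map $\mathbf u\mapsto u_\Lambda$ is continuous, by (C2). By (28), these maps converge uniformly on compact subsets of $\mathcal D\cap\mathcal H^r$. So their limit is continuous. If $\mathbf u$ is smooth, then so is $u$, and it is the classical solution.

**Part 4.** Carry out the whole construction with $\kappa/2$ in place of $\kappa$, and let $\mathbf u,\tilde{\mathbf u}\in\mathcal D$. The solutions are bounded in $\mathcal H^s$, so we may assume that $\|\mathbf u-\tilde{\mathbf u}\|_{\mathcal H^{1/2}}$ is small. By interpolation, $\mathbf u-\tilde{\mathbf u}$ is then small in $C^1\times C^0$. Hence the construction applies to $\mathbf u^\theta=(1-\theta)\mathbf u+\theta\tilde{\mathbf u}$ for all $0\le\theta\le1$.

Let $v=\partial_\theta u^\theta_\lambda$. By (C2) and (6), $\nu v$ is a smooth solution of the Jacobi equation on the $\lambda$-good surface $X^\theta_\lambda$. Since $\|u_\lambda^\theta[t]\|_{\mathcal H^s}\lesssim1$, Lemma 3 gives
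$$\|v[t]\|_{\mathcal H^{1/2}}\lesssim\|v[0]\|_{\mathcal H^{1/2}}\lesssim\|\mathbf u-\tilde{\mathbf u}\|_{\mathcal H^{1/2}}\qquad(t\in I).$$
Integrate in $\theta$ and let $\lambda\to\infty$. ∎

## References

[1] A. Ai, M. Ifrim, D. Tataru, The time-like minimal surface equation in Minkowski space: low regularity solutions, *Invent. Math.* 235 (2024), 745–891; arXiv:2110.15296.

[2] J. L. Bona, R. Smith, The initial-value problem for the Korteweg–de Vries equation, *Philos. Trans. Roy. Soc. London Ser. A* 278 (1975), 555–601.

[3] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[4] T. J. R. Hughes, T. Kato, J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, *Arch. Rational Mech. Anal.* 63 (1977), 273–294.

[5] M. Ifrim, D. Tataru, Local well-posedness for quasi-linear problems: a primer, *Bull. Amer. Math. Soc.* 60 (2023), 167–194.

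[6] G. Moschidis, I. Rodnianski, On well-posedness for the timelike minimal surface equation, arXiv:2504.01244.

[7] J. Simons, Minimal varieties in Riemannian manifolds, *Ann. of Math.* 88 (1968), 62–105.

[8] H. F. Smith, D. Tataru, Sharp local well-posedness results for the nonlinear wave equation, *Ann. of Math.* 162 (2005), 291–366.

[9] T. Tao, Geometric renormalization of large energy wave maps, *Journées Équations aux dérivées partielles* (2004).

[10] D. Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, *J. Amer. Math. Soc.* 15 (2002), 419–442.

[11] M. E. Taylor, *Pseudodifferential Operators and Nonlinear PDE*, Birkhäuser, 1991.
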